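\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

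\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{condition}{Condition}[section]

\begin{document}

\title[Counting with small stabilizers]{Counting integral points on homogeneous varieties with small reductive stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple group over a number field $F$, and let $v$ be a rational vector whose connected stabilizer $H$ lies in no proper parabolic $F$-subgroup. We prove that the number of points of an arithmetic orbit of $v$ in a norm ball is asymptotic to a positive multiple of the volume, under a condition that involves only the real places of $F$. If $F$ is totally imaginary, the condition is empty, and we obtain a necessary and sufficient criterion on $H$ for this asymptotic to hold in every representation. The centralizer of $H$ may be noncompact modulo $H$, and there may be infinitely many intermediate subgroups. The proof combines Ratner's theorem and the Subspace Theorem with Berndtsson's complex Pr\'ekopa theorem.
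\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field. Write $F_\infty=\prod_\sigma F_\sigma$ for the product of its archimedean completions, and $d_\sigma=[F_\sigma:\R]$. Let $\bG$ be a connected semisimple $F$-group, $\Gamma\subset\bG(F)$ an arithmetic subgroup and $\bV$ a representation of $\bG$ over $F$. Fix a vector $v_0\in\bV(F)$ with reductive stabilizer $\bH$, and any norm on the real vector space $\bV(F_\infty)$. Put
\[
N(R):=\big|\{x\in\Gamma v_0 : \norm{x}\le R\}\big|,
\]
and let $\Vol(R)$ be the invariant volume of $\{x\in\bG(F_\infty)v_0:\norm{x}\le R\}$. We ask whether
\begin{equation}\label{asym}
\lim_{R\to\infty}\frac{N(R)}{\Vol(R)}=c\qquad\text{for some }0<c<\infty .
\end{equation}

For stabilizers of finite covolume, this was proved in \cite{DRS93,EM93} in the symmetric case. Eskin, Mozes and Shah \cite{EMS96} treated maximal connected stabilizers. They also found that the points can focus on orbits of an intermediate subgroup, which changes the constant. Zhang allowed intermediate subgroups, provided that $\bH$ is large.

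\begin{thm}[\cite{Zha20}]\label{thmZhang}
Let $F=\Q$ and let the norm be Euclidean. Suppose that $\bH$ is connected, has no nontrivial $\Q$-character and contains the identity component of its centralizer. Suppose also that $\bH(\R)$ meets every component of $\bM(\R)$ for each connected $\Q$-subgroup $\bM\supset\bH$. Then \eqref{asym} holds.
\end{thm}

In \cite{Zha24} large stabilizers are treated for all heights coming from equivariant compactifications. Smaller stabilizers are reached there for specially chosen heights.

Our purpose is to remove the assumption that $\bH$ is large, while keeping the representation and the norm arbitrary. We retain the nondivergence hypothesis of \cite{EMS97}.

\begin{condition}\label{cond1}
$\bH^\circ$ is contained in no proper parabolic $F$-subgroup of $\bG$.
\end{condition}

The second condition uses the growth of volume, which is computed as in \cite{CT10}; see Section \ref{secCpt}. The ball of radius $R$ in $\bG(F_\sigma)v_0$ has volume $\asymp R^{d_\sigma a_\sigma}(\log R)^{b_\sigma}$. The ball in the complex orbit $\bG(\C)v_0$ has volume $\asymp R^{2a}(\log R)^b$, where $(a,b)$ does not depend on the embedding $F\to\C$. Put $A:=\sum d_\sigma a_\sigma$ and $B:=\sum b_\sigma$.

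\begin{condition}\label{cond2}
At each \emph{real} place $\sigma$ of $F$, at least one of the following holds:
\begin{enumerate}
\item[(i)] $(\bN_{\bG}(\bM)/\bM)(F_\sigma)$ is compact for every connected $F$-subgroup $\bM\supsetneq\bH^\circ$;
\item[(ii)] $(a_\sigma,b_\sigma)=(a,b)$.
\end{enumerate}
\end{condition}

Alternative (ii) is a local solubility condition at infinity. It says that one of the boundary strata carrying the complex volume has a real point in the closure of the real orbit. It makes no reference to centralizers or intermediate subgroups.

\begin{thm}\label{thmMain}
Under Conditions \ref{cond1} and \ref{cond2}, the asymptotic \eqref{asym} holds. Moreover, $N(R)\sim c'R^A(\log R)^B$ for some $c'>0$.
\end{thm}

This contains Theorem \ref{thmZhang}. Indeed, the centralizer of $\bH$ is anisotropic there, which gives Condition \ref{cond1}, and all the groups in (i) are finite. When $F$ has no real place we obtain an exact criterion.

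\begin{coro}\label{coroImag}
Let $F$ be totally imaginary, and let $\bH\subset\bG$ be a connected reductive $F$-subgroup without nontrivial $F$-characters. Then \eqref{asym} holds for every $(\bV,v_0,\norm{\cdot})$ with closed orbit and stabilizer $\bH$ if and only if $\bH$ lies in no proper parabolic $F$-subgroup.
\end{coro}

The points can also be counted with weights.

\begin{thm}\label{thmWeights}
Under Conditions \ref{cond1} and \ref{cond2}, the measures $N(R)^{-1}\sum_{x\in\Gamma v_0}\delta_{x/R}$ converge vaguely on $\bV(F_\infty)$.
\end{thm}

Neither condition can be omitted. The first part below gives the ``only if'' half of Corollary \ref{coroImag}.

\begin{prop}\label{propSharp}
\begin{enumerate}
\item Let $F$ be arbitrary. Let $\bH$ be connected and reductive, without nontrivial $F$-characters, and contained in a proper parabolic $F$-subgroup. Then $N(R)=o(\Vol(R))$ for some $v_0$ with closed orbit and stabilizer $\bH$.
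\item Over $\Q$ there is an example with $\bG$ anisotropic, $\bH$ finite, $a_\sigma=a$ and $b_\sigma=b-1$, in which \eqref{asym} fails.
\end{enumerate}
\end{prop}

We add some remarks.
\begin{itemize}
\item Over a totally imaginary field, Theorem \ref{thmMain} applies to every rational vector in every representation of $\SL_1(D)$, for $D$ a central division algebra. It also applies to the stabilizer $\SL_1(D)$ inside the group $\SL(D)$ of the $F$-vector space $D$. There the centralizer is as large as the stabilizer.
\item The constant $c$ is implicit, and we obtain no error term. When Condition \ref{cond1} fails, we do not determine the asymptotic of $N(R)$.
\item We use that the height comes from a norm. Heights attached to arbitrary boundary divisors, as in \cite{Zha24}, are not covered. For rational points of anticanonical height on one-sided compactifications of groups, see \cite{TTT26}.
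\end{itemize}

Here is the idea of the proof. As in \cite{Zha20}, we decompose the volume near the boundary of a resolution. On a typical piece, the translates of the periodic $\bH$-orbit equidistribute along an intermediate $F$-subgroup $\bM$. For large $\bH$ this determines the limit. In general the piece also moves a distance of order $\log R$ along a flat in $\bN_\bG(\bM)/\bM$. We call this motion the \emph{drift}. A priori the flat is only known to have algebraic coordinates, and measure rigidity says nothing about its image modulo $\Gamma$.

The new point is that the flat comes from an $F$-torus. By Berndtsson's theorem, the complex volume lying over a point of $\bN_\bG(\bM)/\bM$ has the form $e^{-\Phi}$ with $\Phi$ plurisubharmonic. This volume is nearly maximal on every Galois conjugate of the flat. If the conjugates did not commute, the total volume would be too large by more than any power of $\log R$. Comparing the exact powers of $\log R$ then shows that the drift causes no oscillation.

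\subsection*{Outline}
Section \ref{secCount} reduces counting to equidistribution. Section \ref{secCpt} describes the pieces. Section \ref{secEqui} finds the subgroup $\bM$, and Section \ref{secDrift} studies the drift. Section \ref{secEnd} completes the proofs.

\section{Equidistribution and counting}\label{secCount}

\subsection{Convention}
Conditions \ref{cond1} and \ref{cond2} are in force until Section \ref{secSharp}. For an $F$-group $\bG$ we write $G=\bG(F_\infty)$ and $G_\sigma=\bG(F_\sigma)$, and likewise for other letters. Representations $W$ are defined over $F$. A \emph{lattice vector} is an element of a fixed $\Gamma$-stable $\mathcal O_F$-lattice in $W$.

We use Kempf's theorem \cite{Kem78} in the following form. Suppose that an $F$-rational vector has a nonclosed orbit under a connected reductive $F$-group. Then there is a nontrivial $F$-cocharacter whose parabolic subgroup is canonically attached to the vector. This parabolic subgroup contains the stabilizer.

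Thus $\bG v_0$ is closed. Condition \ref{cond1} also shows that the centralizer of $\bH^\circ$ is $F$-anisotropic. Replacing $\bH$ by $\bH^\circ$ multiplies the count and the volume by constants. So we assume that $\bH$ is connected, and put $\bU=\bG/\bH$. For $x=g\bH$ and an $\bH$-fixed vector $w$, write $xw:=gw$. The morphism $x\mapsto xv_0$ is finite.

If $G/H$ is compact, the orbit $\Gamma v_0$ is finite and there is nothing to prove. We assume it is noncompact; then $A>0$ by Lemma \ref{lemPos}. Let $\mu_H$ be the invariant probability measure on $H\Gamma/\Gamma$. We always write $T=\log R$. Since the centralizer of $\bH$ is anisotropic, we have the following.

\begin{thm}[\cite{EMS97}]\label{thmND}
The family $\{g\mu_H:g\in G\}$ is tight on $G/\Gamma$.
\end{thm}

\subsection{Reduction to equidistribution}

\begin{prop}\label{propMain}
Let $\varphi\in C_c(V)$, and let $f\in C_c(G/\Gamma)$ or $f=1$. Then
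\[
m_R(\varphi,f):=R^{-A}T^{-B}\int_{G/H}\varphi(xv_0/R)\,(x\mu_H)(f)\,dx
\]
converges as $R\to\infty$. The limit is positive if $f=1$, $\varphi\ge0$ and $\varphi(0)>0$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thmMain} and \ref{thmWeights} assuming Proposition \ref{propMain}]
Put
\[
N_R(\varphi,g):=R^{-A}T^{-B}\sum_{\gamma\in\Gamma/\Gamma\cap H}\varphi(g\gamma v_0/R).
\]
Unfolding as in \cite{DRS93} gives $\int_{G/\Gamma}N_R(\varphi,g)f(g)\,dg=m_R(\varphi,f)$ for a suitable Haar measure. Given $\varphi$ and a compact set $C\subset G$, there is $\varphi'\in C_c(V)$ with $|\varphi(gv)|\le\varphi'(g'v)$ for all $v\in V$ and $g,g'\in C$. Hence the functions $N_R(\varphi,\cdot)$ are locally uniformly bounded. They are then equicontinuous, because $\varphi$ is uniformly continuous. Since they converge weakly, they converge pointwise.

So $N_R(\varphi,e)\to\nu(\varphi)$ for a Radon measure $\nu$. By Theorem \ref{thmND}, some $f\in C_c(G/\Gamma)$ satisfies $m_R(\varphi,f)\ge\frac12m_R(\varphi,1)$ for all $\varphi\ge0$. The comparison with $\varphi'$ then gives $\nu\ne0$. Rescaling $R$ shows that $\nu$ is homogeneous of degree $A>0$. Therefore the unit sphere is $\nu$-null and the unit ball has positive mass. This gives $N(R)\sim c'R^AT^B$ and Theorem \ref{thmWeights}. The same homogeneity argument for $m_R(\cdot,1)$ gives $\Vol(R)\sim c''R^AT^B$ with $c''>0$.
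\end{proof}

\section{Compactifications}\label{secCpt}

\subsection{The volume near the boundary}
By equivariant resolution \cite{Kol07}, $\bU$ has a smooth projective $\bG$-equivariant compactification $\bX$ over $F$ with the following properties. The map $x\mapsto xv_0$ extends to a morphism $\bX\to\mathbb P(\bV\oplus F)$, and the boundary $D$ has strict normal crossings over $\overline F$. After blowing up strata, distinct conjugate components of $D$ are disjoint. Thus every component through an $F_\sigma$-point is defined over $F_\sigma$.

For a geometric component $D_\alpha$, let $\lambda_\alpha$ be the order of the pole of $xv_0$. It is positive because $x\mapsto xv_0$ is proper. Let $\kappa_\alpha+1$ be the order of the pole of an invariant volume form $\omega$ on $\bU$.

Let $a_\sigma$ be the maximum of $\kappa_\alpha/\lambda_\alpha$ over the components meeting the closure of $G_\sigma/H_\sigma$ in $\bX(F_\sigma)$. Call the components attaining it \emph{dominant}. Let $b_\sigma+1$ be the largest number of dominant components through one point of this closure. If $G_\sigma/H_\sigma$ is compact, put $a_\sigma=b_\sigma=0$. Define $(a,b)$ in the same way over $\C$. Lemma \ref{lemCharts}, applied to one local field, shows that these are the exponents of the introduction.

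\begin{lem}\label{lemPos}
If $G_\sigma/H_\sigma$ is noncompact, then $a_\sigma>0$. Likewise $a>0$.
\end{lem}

\begin{proof}
Let $p$ span $\bigwedge^{\rm top}\Lie\bH$. The vector fields coming from $\Lie\bG$ are tangent to $D$. Evaluating $\omega$ on them therefore gives functions with poles of order at most $\kappa_\alpha$. These functions are the coordinates of $x\mapsto xp$; compare \cite[Section 4.3]{Zha20}.

Suppose $a_\sigma\le0$. Then $G_\sigma p$ is bounded, so all unipotent one-parameter subgroups of $G_\sigma$ fix $p$. Each noncompact simple ideal of $\Lie G_\sigma$ thus either lies in $\Lie H_\sigma$ or commutes with it. The second case occurs, since $G_\sigma/H_\sigma$ is noncompact. Up to finite covers, $G_\sigma/H_\sigma$ then has a noncompact simple group as a direct factor, and volumes of balls grow at least like a power of $R$. But $a_\sigma\le0$ bounds them by a power of $\log R$. The proof over $\C$ is the same.
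\end{proof}

Cover the closure of $G_\sigma/H_\sigma$ by finitely many small charts with algebraic coordinates $(y,z)$. Here $y=(y_1,\dots,y_k)$ are equations of the dominant components through the center, and the other components are given by some of the coordinates $z$. At a real place, split the charts into orthants and keep those lying in the orbit. Put
\[
\lambda(t):=\sum_i\lambda_it_i,\qquad \Delta_\sigma:=\{\tau\in\R_{>0}^k:\lambda(\tau)=1\}.
\]
If the orbit is compact, then $k=0$ and we let $\Delta_\sigma$ be a point. A product of charts over all $\sigma$ is \emph{principal} if $k=b_\sigma+1$ wherever the orbit is noncompact. For a principal chart put $\Delta=\prod\Delta_\sigma$. For $s=(\eta,z)$ with all $\eta_i\neq0$, let $x(t,s)$ be the point with coordinates $(e^{-t_i}\eta_i,z)$ at each place.

\begin{lem}\label{lemCharts}
For $\varphi\in C_c(V)$ there are integrable functions $\varrho(\tau,s)$, one for each principal chart, such that for every bounded measurable $\Theta$,
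\[
R^{-A}T^{-B}\int_{G/H}\varphi(xv_0/R)\Theta(x)\,dx=\sum\int_\Delta\int\Theta(x(T\tau,s))\varrho(\tau,s)\,ds\,d\tau+o(1).
\]
The integrand is read as $0$ outside the chart. If $\varphi\ge0$ and $\varphi(0)>0$, then $\sum\iint\varrho>0$.
\end{lem}

\begin{proof}
Use a partition of unity. We describe the substitution at one place with noncompact orbit, and drop the index $\sigma$. In a chart meeting $D$,
\[
xv_0=y^{-\lambda}z^{-\lambda'}\xi,\qquad dx=|y^{-a\lambda}z^{-\kappa'}|^{d}\,j\,d^\times y\,d^*z,
\]
with $\xi$ and $j$ continuous and nowhere zero. The exponents $\lambda',\kappa'$ involve only the boundary coordinates among the $z$, and $\kappa'<a\lambda'$ for each of them. The measure $d^*z$ is multiplicative in those coordinates and additive in the others. Charts with $k=0$ contribute $o(R^{da})$.

For $k\ge1$, choose a continuous $\varrho_0(\eta)\ge0$, supported where the $|\eta_i|$ are comparable, with $\int_{\ker\lambda}\varrho_0(e^u\eta)\,du=1$. Insert this identity and substitute $y=e^{-T\tau}\eta$ with $\lambda(\tau)=1$. Then $xv_0/R=\eta^{-\lambda}z^{-\lambda'}\xi$, and the measure becomes
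\[
R^{da}T^{k-1}|\eta^{-a\lambda}z^{-\kappa'}|^d\,j\,\varrho_0(\eta)\,d\tau\,d^\times\eta\,d^*z .
\]
On the support of $\varphi$ we have $|\eta^{-\lambda}|\ll|z^{\lambda'}|$. So $\tau$ stays within $O(1/T)$ of $\Delta_\sigma$, and integration over $\eta$ leaves $O(|z^{a\lambda'-\kappa'}|^d)$, which is integrable. For $\tau\in\Delta_\sigma$ we have $y\to0$. Dominated convergence on the product of the places proves the lemma.
\end{proof}

\subsection{Lifting to the group}
Fix a principal chart. Call $\tau\in\Delta$ \emph{generic} if every rational affine function vanishing at $\tau$ vanishes on $\Delta$. A \emph{box} is a product $\Omega=\prod\Omega_\sigma$ of small bounded coordinate boxes over the fields $F_\sigma$. On $H$ we use algebraic local coordinates.

\begin{lem}\label{lemSector}
Almost every $(\tau,s)$ has a neighborhood $\Delta_0\times\Omega$ on which $x(T\tau,s)$, for large $T$, has a continuous lift $g(T\tau,s)\in G$ with the following properties. Each component of $g$ is a branch of a fixed algebraic function of the corresponding component of $x$. Put
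\[
\psi_t(s,h):=g(t,s)h,
\]
where $h$ ranges over a box in $H$. Let $\tau\in\Delta_0$ be generic, $E$ an $F$-subspace of a representation $W$, and $\sigma$ a place. Then there are a basis $(e_j)$ of $E\otimes F_\sigma$ with algebraic coordinates, and exponents $m_j\in\Q^k$, such that
\begin{equation}\label{lead}
e^{-T\la m_j,\tau'_\sigma\ra}\psi_{T\tau'}(s,h)e_j\longrightarrow c_j(s,h)\qquad(T\to\infty).
\end{equation}
The convergence is uniform in $(s,h)$ and in $\tau'$ near $\tau$. The $c_j$ are linearly independent analytic functions. The $e_j$ and $m_j$ do not depend on the box in $H$.
\end{lem}

We call $\Delta_0\times\Omega$, together with the lift, a \emph{sector}.

\begin{proof}
Work at one place. There are a subvariety $\bU'\subset\bG$ over $\overline\Q\cap F_\sigma$ and a regular function $q\ne0$ on $\bU$ with two properties. The map $\bU'\to\bU$ is finite \'etale over $\{q\ne0\}$, and every point of $G_\sigma/H_\sigma$ with $q\ne0$ lifts to $\bU'(F_\sigma)$. At a real place, take the Zariski closure of the image of a semialgebraic section defined over $\overline\Q\cap\R$.

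Expand $q$ in powers of $y$. Near a generic direction, one monomial dominates the others. Suppose its coefficient is nonzero at $z_0$. Consider the complex domain where $z$ is near $z_0$ and $t=-\log|y|$ lies in a far translate of a small open convex cone $\mathcal C$ about that direction. There $|q|\ge e^{-C|t|}$. The domain has fundamental group $\Z^k$, so each branch of the covering is a Laurent series
\[
\sum_m g_m(z)y^{-m},\qquad m\in n^{-1}\Z^k,
\]
for some integer $n$. At a real place we choose a branch that is real on our orthant.

By finiteness the branch is $O(e^{C|t|})$. Cauchy's inequalities give $|g_m|\ll e^{C|t|-\la m,t\ra}$ throughout the domain. Hence $g_m=0$ unless $\la m,t\ra\le C|t|$ on $\mathcal C$. The remaining $m$ satisfy $\la m,t\ra\le(C'-\delta|m|)|t|$ on a smaller cone, which we use to define $\Delta_0$. On that cone, a sufficiently distant tail of the series decays faster than any prescribed exponential.

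Let $\tau\in\Delta_0$ be generic and $w\ne0$. Among the $m$ with $g_m(z)hw\not\equiv0$ there is then a unique $m(w)$ maximizing $\la m,\tau_\sigma\ra$. It does not depend on the box in $H$, which is Zariski dense. The subspaces $\{w:\la m(w),\tau_\sigma\ra\le r\}$ form a flag. Take a basis of $E\otimes F_\sigma$ adapted to it, and put $m_j=m(e_j)$. Then \eqref{lead} holds with $c_j=\eta^{-m_j}g_{m_j}(z)he_j$. These functions are independent because the basis is adapted.

It remains to see that the flag is algebraic. The Laurent expansion defines a valuation on the complex function field of a component of $\bU'$. The flag is determined by its values on the coordinates of $ghw$, for $h\in\bH(F)$. This valuation extends the monomial valuation of $\C(\bU)$ with weights $\tau_\sigma$ along the stratum $y=0$. The group $\mathrm{Aut}(\C/\overline\Q)$ fixes the monomial valuation, and so permutes its finitely many extensions. Thus the flag has a finite orbit and is defined over $\overline\Q$.
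\end{proof}

\section{Equidistribution along a subgroup}\label{secEqui}

\subsection{A criterion}
Call a sequence of maps $\theta_n:\Omega\to G$ on a box \emph{tame} if it has the following form. Its $\sigma$-component depends only on $s_\sigma$. The matrix entries $\phi$ of this component are holomorphic on a fixed complex neighborhood of $\overline{\Omega_\sigma}$, and they satisfy nontrivial equations $P(s_\sigma,\phi)=0$ of bounded degree. The maps $\psi_{T_n\tau}$ are tame.

Derivatives and matrix coefficients of tame maps are again algebraic of bounded degree, in real coordinates if necessary. On a complex line, such a function is constant or takes each value a bounded number of times. By Cartwright's theorem \cite[Chapter 2]{Hay94}, its suprema on a small complex ball and on the doubled ball are comparable. Montel's theorem and the sublevel estimate of \cite{NSV03} then give the following, with uniform constants.
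\begin{enumerate}
\item[(T1)] A sequence of such functions that is bounded on a subbox has a subsequence converging, on a complex neighborhood of $\overline\Omega$, to an algebraic function. In particular, suprema over two given subboxes are comparable.
\item[(T2)] There are $C,\alpha>0$ such that $|\{s\in\mathcal B:|\phi(s)|<\ep\sup_{\mathcal B}|\phi|\}|\le C\ep^\alpha|\mathcal B|$ for all small balls $\mathcal B\subset\Omega$ and all $\ep>0$.
\end{enumerate}

The next proof follows the linearization method of \cite{DM93,EMS96}. The device of twisting to a constant unipotent direction is taken from \cite{Sha09}.

\begin{prop}\label{propCrit}
Let $\bL$ be a simply connected semisimple $F$-group, $\Lambda$ an arithmetic subgroup and $\theta_n:\Omega\to L$ a tame sequence. Assume that:
\begin{enumerate}
\item[(a)] the distributions of $\theta_n(s)\Lambda$ are tight;
\item[(b)] along any subsequence, lattice vectors $w_n\in\bigwedge\Lie\bL$ with $\sup_\Omega\norm{\theta_nw_n}$ bounded are eventually fixed by $\bL$.
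\end{enumerate}
Then for $f\in C_c(L/\Lambda)$, the functions $f(\theta_n(\cdot)\Lambda)$ converge weak-$*$ in $L^\infty(\Omega)$ to the mean of $f$.
\end{prop}

\begin{proof}
We use induction on $\dim\bL$, the trivial group being clear. We may pass to subsequences, and it suffices to identify the limit near almost every point.

\emph{Step 1, unipotent invariance.} Suppose the logarithmic derivatives $(\partial_j\theta_n)\theta_n^{-1}$ were bounded. By (a), $\theta_n\gamma_n$ would be bounded for some $\gamma_n\in\Lambda$. The vectors $\gamma_nw$, for a lattice vector $0\ne w\in\Lie\bL$, would contradict (b). So for some coordinate $s_j$ of some $\Omega_\sigma$ there are $M_n\to\infty$ with
\[
M_n^{-1}(\partial_j\theta_n)\theta_n^{-1}\to Y(s_\sigma)\not\equiv0,
\]
by (T1). If $\mathbf e_j$ is the coordinate vector, then $\theta_n(s+r\mathbf e_j/M_n)\theta_n(s)^{-1}\to\exp(rY(s_\sigma))$ for $r\in\C$. The entries of the limit are entire in $r$ and are constant or of bounded valency. They are therefore polynomials, and $Y$ is nilpotent.

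There are finitely many nilpotent orbits. So near almost every point there is an algebraic map $c(s_\sigma)\in L_\sigma$ for which $\Ad(c)Y=Y_0\ne0$ is constant. Replacing $\theta_n$ by $c\theta_n$ changes neither the hypotheses nor the conclusion. Let $\mu$ be a limit of the distributions of $\theta_n\Lambda$ on a relatively compact subbox $\Omega'$. Then $\mu$ is invariant under $U:=\exp(F_\sigma Y_0)$. We must show that $\mu$ is Haar measure.

\emph{Step 2, ergodic components.} For $g\in L$, consider the smallest $\Q$-subgroup of $\Res_{F/\Q}\bL$ containing $g^{-1}Ug$. Over $\C$ the ambient group is a product indexed by the embeddings of $F$, and the Zariski closure of $g^{-1}Ug$ is a product of subgroups of the factors. By minimality, our $\Q$-subgroup is the product of its intersections with the factors. So it equals $\Res_{F/\Q}\bJ(g)$ for a connected $F$-subgroup $\bJ(g)$.

By Ratner's theorem \cite{Rat91} and \cite[Proposition 3.2]{Sha91}, the ergodic component of $\mu$-almost every $g\Lambda$ is the homogeneous measure on $gJ(g)^\circ\Lambda/\Lambda$. Let $\bL_1$ be the smallest normal $F$-subgroup with $U\subset L_1$, and write $\bL=\bL_1\times\bL_2$. Then $\bJ(g)$ either equals $\bL_1$ or is not normal. If $\bJ(g)=\bL_1$ almost everywhere, then $\mu$ is $L_1$-invariant. Its projection to the arithmetic quotient of $L_2$ is Haar measure by induction, and we are done.

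\emph{Step 3, linearization.} Let $\bJ$ be nonnormal and let $C\subset\{g:\bJ(g)=\bJ\}$ be compact. Since there are countably many $\bJ$, it remains to prove $\mu(C\Lambda/\Lambda)=0$.

Let $p$ be a rational generator of $\bigwedge_\R^{\rm top}\Lie J$, and $p_F$ a generator of $\bigwedge_F^{\rm top}\Lie\bJ$. Then $\norm{gp}\asymp\prod_\sigma\norm{g_\sigma p_F}^{d_\sigma}$. We claim that
\begin{equation}\label{nofocus}
\inf_{w\in\Lambda p}\ \sup_\Omega\norm{\theta_nw}\to\infty .
\end{equation}
Otherwise $\prod_\sigma\sup_{\Omega_\sigma}\norm{\theta_{n,\sigma}\gamma_np_F}^{d_\sigma}$ is bounded along a subsequence, for some $\gamma_n\in\Lambda$. Multiplying $\gamma_np_F$ by a unit makes every factor bounded, contrary to (b).

Let $\mathcal A$ be the space of $w$ with $w\wedge X=0$ for all $X\in\Lie U$. For $g\in C$, minimality of $\bJ$ shows that $gp\in\mathcal A$ and $g\Lambda p\cap\mathcal A\subset\{\pm gp\}$. Fix $r>\sup_C\norm{gp}$ and $\ep>0$. Using sup norms, put
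\[
|w|_*:=\max\big(\ep\norm w/r,\ \norm{w\bmod\mathcal A}/\delta\big).
\]
The set $\Lambda p$ is discrete. So for small $\delta$ there is an open neighborhood $\mathcal O$ of $C$ with the following property. For $g\in\mathcal O$ we have $|gp|_*<\ep$, and all vectors of $g\Lambda p$ other than $\pm gp$ have $|\cdot|_*\ge1$.

Let $\mathcal E=\{s\in\Omega':\theta_n(s)\in\mathcal O\Lambda\}$. For $s\in\mathcal E$, choose $w_s\in\Lambda p$ with $|\theta_n(s)w_s|_*<\ep$. Let $\mathcal B_s$ be the largest open ball about $s$ on which $|\theta_nw_s|_*<1$. By \eqref{nofocus} and (T1), for large $n$ these balls are small and lie well inside $\Omega$. So $\sup_{\mathcal B_s}|\theta_nw_s|_*=1$, whereas $|\theta_nw_s|_*<\ep$ on $\mathcal E\cap\mathcal B_s$. By (T2) and the Besicovitch covering theorem, $|\mathcal E|\ll\ep^\alpha$. Hence $\mu(C\Lambda/\Lambda)\ll\ep^\alpha$ for every $\ep$.
\end{proof}

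\subsection{Vectors of bounded growth}
Until the end of Section \ref{secDrift}, fix a sector and a generic $\tau\in\Delta_0$. Write $\psi_T=\psi_{T\tau}$ and $\norm w_T=\sup_{s,h}\norm{\psi_T(s,h)w}$. Let $E$ be an $F$-subspace of a representation. In the bases of Lemma \ref{lemSector},
\begin{equation}\label{diag}
\norm w_T\asymp\max_{\sigma,j}e^{T\la m_{\sigma,j},\tau_\sigma\ra}|w_{\sigma,j}|\qquad(w\in E\otimes F_\infty).
\end{equation}
Following \cite{FW94} (see also \cite{BS21}), put
\[
\deg E:=\sum_{\sigma,j}d_\sigma\la m_{\sigma,j},\tau_\sigma\ra .
\]
By Theorem \ref{thmND}, the distributions of $\psi_T\Gamma$ are tight. In particular $\norm w_T\gg1$ for nonzero lattice vectors. Minkowski's second theorem now gives $\deg E\ge0$. It also shows that $\deg E=0$ if and only if, for all large $T$, the space $E$ is spanned by lattice vectors with $\norm w_T\ll1$.

Consequently, degree zero is preserved by sums, tensor products and images under $\bG$-maps. It is also preserved by $\bH(F)$, because $\norm{hw}_T\asymp\norm w_T$ for fixed $h\in H$. So every representation $W$ has a largest subspace $W^0$ of degree zero, and $W^0$ is $\bH$-stable.

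\begin{lem}\label{lemSub}
If $T_n\to\infty$ and $w_n\in W$ are lattice vectors with $\norm{w_n}_{T_n}\ll1$, then $w_n\in W^0$ for large $n$.
\end{lem}

\begin{proof}
Otherwise we may assume that no $w_n$ lies in $W^0$. Let $E$ be a minimal $F$-subspace containing infinitely many of them. Then $\deg E>0$. By \eqref{diag}, the $w_n$ in $E$ satisfy $\norm{w_n}\ll e^{CT_n}$ and, for some $\delta>0$ and large $n$,
\[
\prod_{\sigma,j}|(w_n)_{\sigma,j}|^{d_\sigma}\le Ce^{-T_n\deg E}\le\norm{w_n}^{-\delta}.
\]
At each place the coordinates are independent linear forms with algebraic coefficients. By the Subspace Theorem \cite[Section 7.2]{BG06}, the lattice solutions of such an inequality lie in finitely many proper subspaces of $E$. This contradicts minimality.
\end{proof}

\begin{lem}\label{lemClosed}
Let $E\subset W$ be $\bH$-stable of degree zero, and let $\iota\in\Hom(E,W)$ be the inclusion. Then the orbit $\bG\iota$ is closed. Moreover, there are $\delta_T\in\Gamma$ stabilizing $E$ such that $\psi_T(s,h)\delta_T\iota$ stays in a compact subset of $G\iota$. The same holds for $\psi_{T\tau'}$, for every $\tau'\in\Delta$ near $\tau$.
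\end{lem}

\begin{proof}
For $h\in\bH(F)$, the map $\xi\mapsto h\xi h^{-1}|_E$ fixes $\iota$ and normalizes the action of $\bG$. If the orbit were not closed, $h$ would normalize Kempf's parabolic subgroup. This contradicts Condition \ref{cond1}.

Choose bases $(w_{T,j})$ of $E$ consisting of lattice vectors with $\norm{w_{T,j}}_T\ll1$. By tightness there are $\gamma_T\in\Gamma$ such that $\psi_T\gamma_T^{-1}$ takes some value in a fixed compact set. The tuples $(\gamma_Tw_{T,j})_j$ are bounded, so they take finitely many values. For each value fix one $T_0$ at which it is taken. For all $T$ with that value, put $\delta_T=\gamma_T^{-1}\gamma_{T_0}$. Then $\delta_Tw_{T_0,j}=w_{T,j}$. So $\delta_T$ stabilizes $E$, and $\psi_T\delta_T\iota$ is bounded in the closed set $G\iota$.

Finally, $\deg E$ is a rational affine function of the direction near $\tau$. It vanishes at the generic point $\tau$, hence identically. So the argument applies to $\tau'$.
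\end{proof}

\subsection{The subgroup attached to a direction}
Let $\bL=\bL(\tau)$ be the $F$-subgroup that fixes $W^0$ pointwise for every $W$. It is normalized by $\bH$. It is already the pointwise stabilizer of $E=W_1^0$ for a single representation $W_1$. So it is the stabilizer of the inclusion $\iota$ of $E$. By Lemma \ref{lemClosed} and Matsushima's criterion, $\bL$ is reductive. We have
\begin{equation}\label{WL}
W^0=W^{\bL}\qquad\text{for every }W.
\end{equation}
Indeed, let $w\in W^\bL$. The map $g\iota\mapsto gw$ on the closed orbit extends to an equivariant polynomial map $\Hom(E,W_1)\to W$. So $w$ lies in a sum of images of tensor powers of $E$ under $\bG$-maps, and hence in $W^0$.

\begin{prop}\label{propFibre}
The group $\bL^\circ$ is semisimple. For $f\in C_c(G/\Gamma)$ put
\[
\bar f(g):=\int_{H/H\cap\Gamma}\int_{L^\circ/L^\circ\cap\Gamma}f(ghl\Gamma)\,dl\,dh,
\]
with probability measures. Then for every $\varrho\in L^1(\Omega)$,
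\[
\int_\Omega\Big[\big(g(T\tau,s)\mu_H\big)(f)-\bar f\big(g(T\tau,s)\big)\Big]\varrho(s)\,ds\longrightarrow0 .
\]
\end{prop}

\begin{proof}
Take $T_n\to\infty$, and let $\delta_n$ be given by Lemma \ref{lemClosed} for $E=W_1^0$. These elements normalize $\bL$. By (T1) we may assume that $\psi_{T_n}\delta_n\iota$ converges. Compose it with an algebraic local section of $G\to G\iota$. On a small box about any given $(s,h)$, and along a subsequence, this gives
\[
\psi_{T_n}\delta_n=\beta_n\theta_n,
\]
where $\beta_n$ converges uniformly and $\theta_n$ is tame with values in $L^\circ$. The orbit of a reductive $F$-subgroup is properly embedded in $G/\Gamma$. So the distributions of $\theta_n$ in $L^\circ/L^\circ\cap\Gamma$ are tight.

Suppose $\theta_nw_n$ is bounded, for lattice vectors $w_n$ in a representation of $\bG$. Then $\norm{\delta_nw_n}_{T_n}\ll1$. By Lemma \ref{lemSub} and \eqref{WL}, $w_n$ is eventually $\bL$-fixed. Every representation of $\bL^\circ$ embeds in one of $\bG$, so the corresponding statement holds for representations of $\bL^\circ$.

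Let $\chi$ be a complex character of $\bL^\circ$ at some place. The functions $\chi\circ\theta_n$ have no zeros. By (T1) and Hurwitz's theorem, the ratios of their values are bounded. Together with tightness, this gives $\gamma_n\in L^\circ\cap\Gamma$ such that $\theta_n\gamma_n$ has bounded image in the maximal torus quotient of $\bL^\circ$. If that quotient were nontrivial, a nonfixed lattice vector $w$ in one of its representations would give $w_n=\gamma_nw$, contradicting the previous paragraph. So $\bL^\circ$ is semisimple.

Now lift $\theta_n$ to the simply connected cover and apply Proposition \ref{propCrit}. Put $f^L(g)=\int f(gl\Gamma)\,dl$. Then $f(\psi_{T_n}\Gamma)-f^L(\beta_n)\to0$ weak-$*$. Also $f^L(\beta_n)=f^L(\psi_{T_n})$, because $\delta_n$ normalizes $L^\circ$ and $\Gamma$. Hence $f(\psi_T\Gamma)-f^L(\psi_T)\to0$ weak-$*$ on $\Omega\times H$. Integrate against $\varrho(s)$ over a fundamental domain for $H\cap\Gamma$.
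\end{proof}

\section{The drift in the normalizer}\label{secDrift}

\subsection{A commutation criterion}
Let $\mathcal Z\subset\GL_n(\C)$ be a connected self-adjoint algebraic group, and let $K$ be its unitary subgroup. We regard a left $K$-invariant function on $\mathcal Z$ as a function on the symmetric space $K\backslash\mathcal Z$. If it is plurisubharmonic, it is geodesically convex. Indeed, for Hermitian $Y$, its restriction to $\zeta\mapsto\exp(\zeta Y)u$ is subharmonic and independent of $\operatorname{Im}\zeta$.

\begin{prop}\label{propCommute}
Let $Y_1,\dots,Y_m\in\Lie\mathcal Z$ be Hermitian, with rational eigenvalues and $\sum Y_j=0$. Let $\Phi_T$ be left $K$-invariant plurisubharmonic functions on $\mathcal Z$, uniformly Lipschitz on $K\backslash\mathcal Z$. Suppose that, as $T\to\infty$,
\[
\Phi_T(\exp TY_j)\le O(1)\quad\text{for all }j,\qquad\int_{\mathcal Z}e^{-\Phi_T}\ll T^b .
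\]
Then the $Y_j$ commute.
\end{prop}

\begin{proof}
By the Lipschitz bound, every $1$-separated set $P\subset K\backslash\mathcal Z$ satisfies
\begin{equation}\label{pack}
\sum_{u\in P}e^{-\Phi_T(u)}\ll T^b .
\end{equation}
The tori $\exp(\C Y_j)$ generate a connected self-adjoint algebraic group $\mathcal Z'$. Suppose it is not abelian. Then its symmetric space has exponential growth. Let $\mathcal B_\rho\subset\mathcal Z'$ be the preimage of the closed ball of radius $\rho$ about the base point, and put $M_T(\rho)=\max_{\mathcal B_\rho}\Phi_T$. By \eqref{pack}, there is $c>0$ with
\[
M_T(\rho)\ge c\rho-b\log T-O(1).
\]
The base point is the center of mass of the points $\exp TY_j$. So $M_T(0)\le O(1)$ by convexity. For large $T$ there is therefore an integer $\rho_T\le\sqrt T$ with $M_T(\rho_T+1)-M_T(\rho_T)\ge c/2$. Define
\[
\Psi_T(u):=\max_{v\in\mathcal B_{\rho_T}}\Phi_T(vu)-M_T(\rho_T)\qquad(u\in\mathcal Z').
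\]
These functions are plurisubharmonic, left invariant under $K\cap\mathcal Z'$, and uniformly Lipschitz. They satisfy $\Psi_T(e)=0$, $\max_{\mathcal B_1}\Psi_T\ge c/2$ and $\Psi_T(\exp TY_j)\le O(\sqrt T)$. By convexity, $\Psi_T(\exp rY_j)\le O(r/\sqrt T)$ for $0\le r\le T$. A subsequential limit $\Psi$ is thus nonconstant, and $\Psi\le0$ on all the rays $\exp(\R_{\ge0}Y_j)$.

We show that $\Psi$ must be constant. Let $k(v)$ be the probability density on $\mathcal Z'$ proportional to $\exp(-\norm v^2-\norm{v^{-1}}^2)$, with the Hilbert--Schmidt norm. Put
\[
\widetilde\Psi(u):=\int k(v)\Psi(vu)\,dv=\int k(vu^{-1})\Psi(v)\,dv .
\]
The first formula shows that $\widetilde\Psi$ is plurisubharmonic and invariant, and that $\widetilde\Psi-\Psi$ is bounded. The second shows that it is real analytic. Each function $r\mapsto\widetilde\Psi(\exp rY_j)$ is convex and bounded above for $r\ge0$, so its derivative at $0$ is nonpositive. These derivatives sum to zero, so they all vanish. Each function is then constant for $r\ge0$, and by analyticity for all $r$.

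Thus $\Psi$ is bounded on $\exp(\R Y_j)$. For fixed $u$, the set $u\exp(i\R Y_j)$ is bounded. By the Lipschitz property, the subharmonic function $\zeta\mapsto\Psi(u\exp\zeta Y_j)$ is bounded on $\C$, hence constant. So $\Psi$ is right invariant under all $\exp(\C Y_j)$, and therefore constant. This is a contradiction.
\end{proof}

\subsection{The drift and its conjugates}
Let $\bM=\bL\bH$, a reductive $F$-group. Choose $W$ such that $\bM$ is the pointwise stabilizer of $E:=W^\bM$, and let $\iota$ be the inclusion of $E$. The projection of $W^\bL$ onto its $\bH$-invariants is an $F$-linear combination of elements of $\bH(F)$. It is therefore uniformly bounded for $\norm\cdot_T$. By \eqref{WL} we get $\deg E=0$, so Lemma \ref{lemClosed} applies. Its elements $\delta_T$ normalize $\bM$.

Choose a connected reductive $F$-subgroup $\bZ$ that centralizes $\bM$, such that $\bZ\cap\bM$ is finite and $\bZ\bM$ has finite index in $\bN_\bG(\bM)$. It centralizes $\bH$, so it is $F$-anisotropic. It acts on $E$ with finite kernel and determinant one. We identify its Lie algebra with its image.

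At each place, Lemma \ref{lemSector} gives a flag in $E\otimes F_\sigma$ whose graded pieces are labelled by exponents $m$. Call a Hermitian form on $E\otimes_\sigma\C$ \emph{admissible} if the image of $\bZ(\C)$ is self-adjoint. Such a form splits the flag orthogonally. Let $Y(t)$ be the operator acting by $\la m,t\ra$ on the summand labelled $m$.

\begin{lem}\label{lemDrift}
For every admissible form and every $t$, we have $Y(t)\in\Lie\bZ(\C)$. At a real place satisfying Condition \ref{cond2}(i), all the exponents are zero.
\end{lem}

\begin{proof}
Let $\tau'$ be near $\tau$. The elements of a compact subset of $G\iota$ are uniformly injective. So Lemma \ref{lemClosed} and \eqref{diag} give $u_T\in Z_\sigma$ with
\[
\norm{\exp(TY(\tau'_\sigma))w}\asymp\norm{\delta_T^{-1}w}\asymp\norm{u_Tw}\qquad(w\in E\otimes F_\sigma).
\]
In the symmetric space of $\GL(E\otimes_\sigma\C)$, the ray $\exp(TY(\tau'_\sigma))$ thus stays within bounded distance of the totally geodesic orbit of $\bZ(\C)$. It starts on that orbit, so by convexity of the distance it lies in it. The first claim follows by linearity. If $Z_\sigma$ is compact, the ray is bounded and all exponents vanish.

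It remains to check that $\bM^\circ\ne\bH$, since (i) then makes $Z_\sigma$ compact. Suppose $\bM^\circ=\bH$. Then $x(T\tau,\Omega)$ lies in the right translate by $\delta_T^{-1}$ of a fixed compact subset of $G/H$. This translation preserves the invariant measure. But $x(T\tau,\Omega)$ has volume $\gg e^{AT}$, a contradiction.
\end{proof}

Call $\sigma$ \emph{geometric} if it is complex, or real and satisfies (ii). At such a place, $y=0$ is an open part of a component $\Sigma$ of an intersection of $b+1$ divisors that are dominant over $\C$. For $w\in E\otimes_\sigma\C$, the map $x\mapsto xw$ is regular on $\bU$. For $t$ near $\tau_\sigma$, the labelled flag records the pole order of this map for the monomial valuation with weights $t$ along $\Sigma$. This description is compatible with field automorphisms of $\C$.

Fix an embedding $F\subset\C$, and apply all automorphisms of $\C$ that carry $\sigma$ to it. We obtain a finite set $I_\sigma$ of strata $\Sigma_i$, each with an ordering of its divisors and a labelled flag in $E_\C$. The group $\mathrm{Aut}(\C/F)$ permutes $I_\sigma$. Let $I$ be the disjoint union of the $I_\sigma$ over all geometric places.

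Let $\mathcal Z$ be the image of $\bZ(\C)$ in $\GL(E_\C)$, and fix an admissible form. For $i\in I$ we get a linear family $Y_i(t)$, $t\in\R^{b+1}$, of commuting Hermitian operators. They lie in $\Lie\mathcal Z$. Indeed, for rational $t$ near $\tau_\sigma$, the flag with weights $\la m,t\ra$ is induced by a rational cocharacter of $\bZ$. This property survives conjugation, and the geodesic argument of Lemma \ref{lemDrift} applies again. For $i\in I_\sigma$, the number
\[
r_\sigma:=\dim Y_i(\ker\lambda)
\]
depends only on the exponents, and so only on $\sigma$.

\subsection{A plurisubharmonic volume function}
We need the following form of Berndtsson's theorem \cite{Ber98}; see \cite[Theorem 2.3]{BB17}.

\begin{thm}\label{thmBer}
Let a compact group act holomorphically on a bounded Stein domain $\mathcal D$ in a Stein manifold, preserving a holomorphic volume form $\omega$. Suppose that all invariant holomorphic functions on $\mathcal D$ are constant. If $\phi(x,u)$ is plurisubharmonic in $(x,u)$ and invariant in $x$, then $u\mapsto-\log\int_{\mathcal D}e^{-\phi(x,u)}|\omega|^2$ is plurisubharmonic.
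\end{thm}

Give $\bV_\C$ and $W_\C$ Hermitian norms invariant under a maximal compact subgroup of $\bG(\C)$. Give $\Hom(E_\C,W_\C)$ the Hilbert--Schmidt norm. Let $\mathcal D_T=\{x\in\bU(\C):\norm{xv_0}<e^T\}$. For a large constant $n_0$, define $\Phi_T$ on $\mathcal Z$ by
\[
e^{-\Phi_T(u)}:=e^{-2aT}\int_{\mathcal D_T}\big(1+\norm{x\iota u^{-1}}^2\big)^{-n_0}|\omega|^2 .
\]

\begin{lem}\label{lemPhi}
\begin{enumerate}
\item The functions $\Phi_T$ are plurisubharmonic, left $K$-invariant and uniformly Lipschitz.
\item $\int_{\mathcal Z}e^{-\Phi_T}\ll T^b$.
\item For $i\in I_\sigma$, and uniformly for $t$ in a neighborhood $\Delta'_\sigma$ of $\tau_\sigma$ in $\Delta_\sigma$,
\[
e^{-\Phi_T(\exp TY_i(t))}\gg T^{b-r_\sigma}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $\mathcal D_T$ is bounded and Stein. It is connected, because $\norm{gv_0}$ is convex on the symmetric space of $\bG(\C)$. A holomorphic function invariant under the compact group is killed by $\Lie\bG(\C)$, and is therefore constant. Apply Theorem \ref{thmBer} to $\phi=n_0\log(1+\norm{x\iota u^{-1}}^2)$. The other two claims follow from the bound
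\[
|\Phi_T(vu)-\Phi_T(u)|\le2n_0\log\max(\norm v_{\rm op},\norm{v^{-1}}_{\rm op}).
\]

(2) Let $r\ge1$, and suppose $\norm{x\iota u^{-1}}\le r$ for both $u=u_0$ and $u=u_1$. The orbit $\bG\iota$ is closed and consists of injective maps. By the Nullstellensatz applied to the maximal minors, $x\iota u_0^{-1}$ has a left inverse of norm $O(r^C)$. So $\norm{u_0u_1^{-1}}\ll r^{C+1}$. The set of all such $u$ therefore has Haar measure $O(r^{C'})$, uniformly in $x$. For large $n_0$, the integral over $u$ is then bounded uniformly in $x$. Finally, $\mathcal D_T$ has volume $O(e^{2aT}T^b)$.

(3) Use coordinates $(y,z)$ near a general point of $\Sigma_i$. Let $t'=-\log|y|$ be large and lie in a small cone about $\tau_\sigma$. The description of the flag by pole orders gives $\norm{x\iota\exp(-Y_i(t'))}\ll1$. We also have $\norm{xv_0}\ll e^{\lambda(t')}$, and the volume has density $\gg e^{2a\lambda(t')}$ with respect to $dt'$. For suitable constants $C$ and $C'$, restrict to
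\[
T-C-1\le\lambda(t')\le T-C,\qquad\norm{Y_i(t'-Tt)}\le C' .
\]
These $t'$ form a set of measure $\gg T^{b-r_\sigma}$. The corresponding points lie in $\mathcal D_T$, and the integrand is $\gg1$ there.
\end{proof}

\subsection{Rationality of the drift}

\begin{prop}\label{propTorus}
There are an anisotropic $F$-torus $\bS\subset\bZ$ and linear maps $Y_\sigma:\R^k\to\Lie S_\sigma$, one for each place, such that:
\begin{enumerate}
\item $E\otimes F_\sigma$ has a basis $(e_j)$ adapted to its flag with $Y_\sigma(t)e_j=\la m_j,t\ra e_j$;
\item $Y:=(Y_\sigma)_\sigma$ vanishes at some point of the affine span of $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
At nongeometric places take $Y_\sigma=0$, by Lemma \ref{lemDrift}. At each geometric place choose a basis $t_{\sigma,0},\dots,t_{\sigma,b}$ of $\R^{b+1}$ consisting of rational points of $\Delta'_\sigma$. Let $t_\sigma^*$ be their sum. Note that $\Delta'_\sigma$ does not depend on the admissible form.

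\emph{Step 1, balancing.} We choose the admissible form so that
\begin{equation}\label{balance}
\sum_\sigma\sum_{i\in I_\sigma}Y_i(t_\sigma^*)=0 .
\end{equation}
This is the argument of Kempf and Ness \cite{KN79}. Let $E_{i,1}\subset E_{i,2}\subset\cdots$ be the $i$-th flag, and let $c_{i,1}<c_{i,2}<\cdots$ be the eigenvalues of $Y_i(t^*_\sigma)$. Let $p_{i,l}$ span $\bigwedge^{\rm top}E_{i,l}$. For a sufficiently divisible $n$, put
\[
p=\bigotimes_{i,l}p_{i,l}^{\otimes n(c_{i,l+1}-c_{i,l})},
\]
the product running over the proper subspaces of the flags. Let the Galois group permute the tensor factors as it permutes $I$. This defines a representation of $\bZ$ over $F$ in which the line of $p$ is rational. Since $\bZ$ is anisotropic, Kempf's theorem shows that $\mathcal Zp$ is closed. After translating the form by an element of $\mathcal Z$, the norm $\norm{up}$ is minimal at $u=e$.

For Hermitian $X\in\Lie\mathcal Z$, the derivative of $\log\norm{\exp(rX)p_{i,l}}$ at $0$ is $\tr(XP_{i,l})$, where $P_{i,l}$ is the orthogonal projection onto $E_{i,l}$. Now $Y_i(t_\sigma^*)+\sum_l(c_{i,l+1}-c_{i,l})P_{i,l}$ is scalar, and $\tr X=0$. So the left side of \eqref{balance} is orthogonal to every such $X$. It is itself such an element, so it vanishes.

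\emph{Step 2, the torus.} By \eqref{balance}, the operators $Y_i(t_{\sigma,l})$ sum to zero. By Lemma \ref{lemPhi} and Proposition \ref{propCommute}, they commute.

Let $\mathfrak q\subset\Lie\mathcal Z$ be the common stabilizer of the flags. It is defined over $F$. An element lies in $\mathfrak q$ exactly when its weights under all the $\ad Y_i(t_{\sigma,l})$ are nonpositive. Since these operators commute and sum to zero, $\mathfrak q$ is the centralizer of the $Y_i(t_{\sigma,l})$. Its center is thus the Lie algebra of an $F$-torus $\bS\subset\bZ$, and it contains every $Y_i(t)$.

Elements of $\Lie\bS(\C)$ are semisimple and preserve the flags. So $Y_i(t)$ is the only one that acts on the graded pieces of the $i$-th flag by the scalars $\la m,t\ra$. For rational $t$, the Galois group therefore permutes the $Y_i(t)$ with $i\in I_\sigma$. Transport one of them back to the place $\sigma$, and extend linearly in $t$. This defines $Y_\sigma$. By uniqueness it is real when $\sigma$ is real. This proves (1).

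\emph{Step 3, the radial direction.} Fix a geometric $\sigma$ and a rational $t\in\Delta'_\sigma$. The sum $\sum_{i\in I_\sigma}Y_i(t)$ is a Galois-invariant rational cocharacter of the anisotropic torus $\bS$, so it is zero. Convexity and Lemma \ref{lemPhi}(3) give $e^{-\Phi_T(e)}\gg T^{b-r_\sigma}$. By convexity again, the same bound holds on
\[
\{\exp(rY_i(t)):0\le r\le T,\ t\in\Delta'_\sigma\}.
\]
If $Y_i(\R^{b+1})$ had dimension $r_\sigma+1$, this set would contain a $1$-separated set of $\gg T^{r_\sigma+1}$ points. The sum in \eqref{pack} would be $\gg T^{b+1}$, which is impossible. So $Y_i(\R^{b+1})=Y_i(\ker\lambda)$, and $Y_i$ vanishes somewhere on $\{\lambda=1\}$. The map $Y_\sigma$ has the same kernel as $Y_i$. This proves (2).
\end{proof}

\section{Conclusion of the proof}\label{secEnd}

\subsection{Proof of Proposition \ref{propMain}}
The case $f=1$ is contained in Lemma \ref{lemCharts}. Let $f\in C_c(G/\Gamma)$. By that lemma, we must show that
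\[
\mathcal I(T):=\iint\big(x(T\tau',s)\mu_H\big)(f)\,\varrho(\tau',s)\,ds\,d\tau'
\]
converges, for every principal chart and every integrable $\varrho$. The first factor is bounded, so we may split the domain into countably many measurable parts. By Lemma \ref{lemSector}, we may assume that $\varrho$ is supported in one sector.

A subspace of degree zero at a generic $\tau$ has degree zero near $\tau$. Hence $\bL(\tau')\subset\bL(\tau)$ for generic $\tau'$ near $\tau$. Since there are countably many $F$-subgroups, the sets on which $\bL(\cdot)$ is constant are Borel. We may therefore assume that, on the set where $\varrho\ne0$, the point $\tau'$ is generic, lies in a small neighborhood of one generic $\tau$, and has $\bL(\tau')=\bL(\tau)$. Proposition \ref{propFibre} and dominated convergence give
\[
\mathcal I(T)=\iint\bar f\big(g(T\tau',s)\big)\varrho(\tau',s)\,ds\,d\tau'+o(1).
\]

Let $\bM$, $\iota$, $\bS$ and $Y$ be attached to $\tau$. The function $\bar f$ is uniformly continuous under left translations. It is right invariant under $S\cap\Gamma$ and under $M':=L^\circ H$, an open subgroup of finite index in $M$.

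By \eqref{lead} and Proposition \ref{propTorus}(1), the path $T\mapsto g(T\tau',s)\exp(-TY(\tau'))\iota$ converges in the closed orbit $G\iota\cong G/M$. Its continuous lift to the finite cover $G/M'$ therefore converges too. The limit $\beta(\tau',s)$ is a measurable function of $(\tau',s)$. Since $S$ commutes with $M'$, we obtain
\[
\mathcal I(T)=\iint\bar f\big(\beta(\tau',s)\exp(TY(\tau'))\big)\varrho(\tau',s)\,ds\,d\tau'+o(1).
\]

The group $\mathcal T=S/S\cap\Gamma$ is compact and abelian, because $\bS$ is anisotropic. The map $(\tau',s)\mapsto\varrho(\tau',s)\bar f(\beta(\tau',s)\,\cdot\,)$ is integrable with values in $C(\mathcal T)$. It can be approximated in $L^1$ by finite sums $\sum\varrho_\chi(\tau',s)\chi$, where the $\chi$ are characters of $\mathcal T$. So it suffices to treat
\[
\iint e^{iT\ell(\tau')}\varrho_\chi(\tau',s)\,ds\,d\tau',\qquad i\ell=d\chi\circ Y .
\]
If $\ell$ is not constant on $\Delta$, this tends to zero by the Riemann--Lebesgue lemma. If $\ell$ is constant on $\Delta$, then it vanishes there by Proposition \ref{propTorus}(2), and the integral does not depend on $T$. This proves Proposition \ref{propMain}, and with it Theorems \ref{thmMain} and \ref{thmWeights}. \qed

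\subsection{Proof of Proposition \ref{propSharp}}\label{secSharp}
(1) The group $\bH$ lies in a Levi subgroup $\mathbf C$ of the parabolic, and $\mathbf C$ is the centralizer of a nontrivial $F$-cocharacter $\chi$. Let $\bN^\pm$ be the unipotent subgroups on which $\chi$ has positive and negative weights. A generator $w$ of $\bigwedge^{\rm top}\Lie\bN^+$ is fixed by $\bN^+\bH$ and has positive $\chi$-weight. Let $u_0$ be a rational vector with closed orbit and stabilizer $\bH$. Then
\[
v_0:=u_0\oplus(u_0^{\otimes k}\otimes w^{\otimes l})
\]
also has closed orbit and stabilizer $\bH$.

For $\gamma\in\Gamma$, the product formula gives $\prod_\sigma\norm{\gamma w}_\sigma^{d_\sigma}\gg1$. Also $\norm{\gamma u_0}_\sigma\gg1$ at every place. So $\norm{\gamma v_0}\le R$ implies $\norm{\gamma u_0}\ll R^{[F:\Q]/k}$. Hence $N(R)\ll R^{C_0/k}$, with $C_0$ independent of $k$ and $l$.

Now consider $g=n^-\chi(R^{-\ep})n^+c$. Here $n^-$ and $c$ range over fixed compact neighborhoods of the identity in $N^-$ and $\mathbf C(F_\infty)$, and $n^+\in N^+$ satisfies $\norm{\log n^+}\le R^{\ep_0}$. Choose $\ep_0$ small and then $\ep$ much smaller, independently of $k$ and $l$. Then $\norm{gu_0}\ll R$ and $\norm{gw}\ll R^{-\ep}$. The invariant measure is a product measure on the open set $N^-N^+\mathbf C(F_\infty)/H$, so the points $gH$ fill a set of volume $\gg R^{\ep_0/2}$. If $l\ge k/\ep$, they satisfy $\norm{gv_0}\ll R$. Thus $\Vol(R)\gg R^{\ep_0/2}$, and it suffices to take $k>2C_0/\ep_0$.

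(2) Let $F'$ be a real quadratic field. Let $D_1$ be an indefinite quaternion division algebra over $\Q$ containing $F'$. Let $D_2$ be a quaternion algebra over $F'$ ramified at exactly one real place. The group
\[
\bG=\SL_1(D_1)\times\Res_{F'/\Q}\SL_1(D_2)
\]
is $\Q$-anisotropic, and $G=\SL_2(\R)\times\SL_2(\R)\times\mathrm{SU}(2)$. Take $\Gamma=\Gamma_1\times\Gamma_2$. The algebra $D_1$ acts on $F'^2$; let $e$ be an eigenvector of its subfield $F'$. Put $v_0=e\otimes1$ in the $\Q$-vector space $F'^2\otimes_{F'}D_2$. Its stabilizer is finite.

Take the maximum of Euclidean norms at the two places of $F'$. Then, for a basis $e_1,e_2$ of $\R^2$ consisting of eigenvectors of $F'$,
\[
\norm{(g,l,l')v_0}=\max\big(\norm{ge_1}\norm l,\ \norm{ge_2}\big).
\]
The ball $\{\norm l\le r\}$ has volume $\ll r^2$, and for large $r$ it contains $\asymp r^2$ points of the cocompact lattice $\Gamma_2$. For fixed $ge_2$, the integral of $\norm{ge_1}^{-2}$ over the stabilizer of $e_2$ is a constant independent of $ge_2$. Hence
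\[
\Vol(R)\ll\int_{\norm{ge_2}\le R}R^2\norm{ge_1}^{-2}\,dg\ll R^4 .
\]

A unit of $F'$ gives $g_0\in\Gamma_1$ with $g_0e_1=\epsilon^{-1}e_1$ and $g_0e_2=\epsilon e_2$, where $\epsilon>1$. Put $R_n=\epsilon^n\norm{e_2}$. The elements of $\{g_0^n\}\times\Gamma_2$ with $\norm l\le R_n/\norm{g_0^ne_1}\asymp R_n^2$ give $\gg R_n^4$ points of norm exactly $R_n$. So $N$ jumps by $\gg\Vol(R_n)$ at $R_n$. Since $\Vol$ is continuous, \eqref{asym} fails.

Restricting the integral above to $\norm{ge_1}\le R/2$ gives the matching lower bound, so $(a_\sigma,b_\sigma)=(4,0)$. Over $\C$, the volume is comparable to the integral of $R^8\norm{ge_1}^{-4}\norm{ge_2}^{-4}$ over $\norm g\ll R$ in $\SL_2(\C)$. The same computation shows that this is $\asymp R^8\log R$. Thus $(a,b)=(4,1)$. \qed

\end{document}
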